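\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\sk}{\mathfrak c}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}

\title{Standard symplectic manifolds from positive isotopies.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the square of every Stein filling of the standard contact sphere is deformation equivalent to the standard symplectic ball. More generally, if a Weinstein manifold $X$ has non-orderable contact boundary or displaceable skeleton, then $X\times Y$ is flexible for every Weinstein manifold $Y$ of real dimension at least four. The proof converts a positive isotopy which displaces a cocore into a loose chart.
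\end{abstract}

\maketitle

\section{Introduction.}

This paper is about Weinstein manifolds which are \emph{empty}, in the sense that their symplectic cohomology and wrapped Fukaya category vanish. We ask when such a manifold is forced to be standard.

Maydanskiy \cite{May} used Lefschetz fibrations to build empty manifolds diffeomorphic to non-empty ones. Maydanskiy--Seidel \cite{MaS} and Abouzaid--Seidel \cite{AS} then showed that such manifolds are abundant. The flexible manifolds of Cieliebak--Eliashberg \cite{CE} are empty and are classified by topological data, but the work of Harris \cite{Ha} and Murphy--Siegel \cite{MuS} shows that empty manifolds need not be flexible.

The basic test case is a filling of the standard contact sphere $S^{2n-1}$, or equivalently a symplectic structure which is standard at infinity. For $n=2$ an exact filling is standard, by Gromov \cite{Gr}. For $n\geq3$ it is diffeomorphic to a ball, by Eliashberg, Floer and McDuff \cite[Theorem 1.5]{Mc}, and its symplectic cohomology vanishes, by Seidel and Smith \cite[Section 6]{Se}. Whether it is symplectically standard is a well-known open problem \cite[Chapter 14]{McS}, even for Stein fillings. We prove that a Stein filling becomes standard as soon as it is multiplied by anything of complex dimension at least two.

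\begin{thm}\label{main}
Let $X$ be the completion of a Weinstein (for instance, Stein) filling of the standard contact sphere $S^{2n-1}$, $n\geq2$. Then:
\begin{itemize}
\item For every Weinstein manifold $Y$ of real dimension at least four, $X\times Y$ is deformation equivalent to $\C^n\times Y$.
\item $X\times X$ is deformation equivalent, and hence exact symplectomorphic, to $\C^{2n}$. The product of any two such fillings is likewise standard.
\end{itemize}
\end{thm}

A product with $\C$ is subcritical, and so retains only topological information \cite{CE,EOY}. Products with $T^*S^2$, or with $X$ itself, are different: they preserve non-vanishing of symplectic cohomology over a field. For example, Seidel and Smith obtained the first exotic Stein structures on Euclidean space from powers of Ramanujam's surface \cite{SS}.

Theorem \ref{main} is a consequence of a general flexibility theorem.

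\begin{thm}\label{general}
Let $X$ be a Weinstein manifold of dimension $2n\geq4$ with one of the following properties.
\begin{itemize}
\item[(a)] The contact boundary of $X$ is non-orderable: it admits a contractible positive loop of contactomorphisms.
\item[(b)] The skeleton of $X$ can be displaced from itself by a compactly supported Hamiltonian isotopy.
\item[(c)] Each cocore of $X$ is properly embedded, and can be displaced from itself by a Hamiltonian isotopy which is non-negative at infinity (Definition \ref{posdisp}).
\end{itemize}
Then $X\times Y$ is flexible for every Weinstein manifold $Y$ of dimension at least four.
\end{thm}

These hypotheses are the usual geometric reasons for emptiness. The vanishing of Floer-theoretic invariants was proved under (a) by Albers--Merry \cite{AM} and Chantraine--Colin--Dimitroglou Rizell \cite{CCD}, and under (b) by Kang \cite{Ka}. Condition (c) is the geometric counterpart of the argument in \cite{May}, where the unit of a thimble is shown to die after wrapping. Theorem \ref{general} upgrades vanishing to an $h$-principle, at the cost of four dimensions, however complicated $X$ is. In the opposite direction, Liu \cite{Liu} constructed contractible positive loops of loose Legendrians. Products were previously known to be flexible when one factor is flexible \cite{MuS}.

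Several ideas in the proof come from elsewhere. We treat the trace of a positive isotopy as a mapping cone, in the spirit of Nadler--Tanaka \cite{NT}. The use of extra cotangent directions to simplify Lagrangian discs appears in Courte--Ekholm \cite{CoE} and Lazarev--Sylvan--Tanaka \cite{LST}. The deformation in Section \ref{construction} is modelled on Smale's handle trading.

The paper is organized as follows. Section \ref{background} recalls Weinstein manifolds and loose Legendrians. Section \ref{positive} shows that positive loops displace cocores. Section \ref{construction} contains the main construction, an isotopy of a Legendrian which touches the skeleton. Section \ref{finding} turns this isotopy into a loose chart, and Section \ref{identifying} proves the two theorems. The last section says what remains open.

\section{Weinstein manifolds and loose Legendrians.}\label{background}

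We follow \cite{CE}. A \emph{Weinstein manifold} $(X^{2n},\lambda)$ will always be the completion of a Weinstein domain. Thus $d\lambda$ is symplectic, and the Liouville field $Z$ is gradient-like for an exhausting Morse function with finitely many critical points. We write $Z^w$ for the time $w$ flow of $Z$. A \emph{deformation equivalence} is a diffeomorphism of domains followed by a Weinstein homotopy. It induces an exact symplectomorphism of the completions.

The zeros of $Z$ have index at most $n$, and those of index less than $n$ are \emph{subcritical}. The \emph{skeleton} $\sk=\sk_X$ is the union of the stable manifolds of all zeros. It is compact, and it attracts every compact set under the backward flow. A zero $p$ of index $n$ has a Lagrangian stable manifold $S_p$ and a Lagrangian unstable manifold $C_p$, called its \emph{cocore}. They meet transversally at $p$, and $\lambda$ vanishes on both.

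\begin{dfn}
We call $X$ \emph{generic} if no trajectory of $Z$ runs from a zero of index $n$ to another zero.
\end{dfn}

Equivalently, the cocores are properly embedded. This can be arranged by a small Weinstein homotopy. If $X$ is generic, then $C_p\cap\sk=\{p\}$, and $\sk$ coincides with $S_p$ near $p$. At infinity $C_p$ is the cone over a Legendrian sphere, the \emph{belt sphere}. The Morse function can then be chosen so that a sublevel set $X^{\rm sub}$ contains exactly the subcritical zeros. The manifolds $S_p$ meet $\partial X^{\rm sub}$ in the \emph{attaching link}.

We give $J^1\R^N$ its standard contact form and write $j^1f$ for the Legendrian graph of a function $f$. Let $\gamma\subset J^1\R$ be a Legendrian arc whose front has one cusp and one crossing, such as
\begin{equation}\label{fish}
z=\pm u^{3/2}(1-u),\qquad 0\leq u<1+\delta .
\end{equation}
Let $\Sigma$ be a closed subset of a contact manifold of dimension $2N+1\geq5$. A \emph{loose chart} for $\Sigma$ is a relatively compact open set $R$ such that $(R,R\cap\Sigma)$ is contactomorphic to
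\[
(Q\times V,\ \gamma\times\{\text{zero section}\}).
\]
Here $Q\subset J^1\R$ is a box around $\gamma$, and $V\subset T^*\R^{N-1}$ is a box which is sufficiently large compared with $Q$. The precise size condition is in \cite{Mu} and \cite[Section 7.7]{CE}. We only use the following two standard facts; compare \cite[Section 2.2]{CM}.

\begin{lem}\label{loosefacts}
\begin{enumerate}
\item Suppose that over an open subset of $\R^N$ the front of a Legendrian in $J^1\R^N$ is the product of \eqref{fish} with a disc, up to a diffeomorphism $(y,z)\mapsto(f(y),a(y)z+b(y))$. Then the Legendrian has a loose chart.
\item If $R$ is a loose chart for $\Sigma\subset(M,\beta)$, then $R\times T^*\R^j$ contains a loose chart for $\Sigma\times\R^j\subset(M\times T^*\R^j,\beta-p\,dq)$.
\end{enumerate}
\end{lem}

\begin{proof}
In (1), the diffeomorphism lifts to a contactomorphism of jet spaces. The Legendrian becomes $\gamma$ times the zero section of the full cotangent bundle of a disc. The fibers of this bundle are unbounded, so there is room for a box $V$ of any size.

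In (2), a contactomorphism $f$ with conformal factor $e^h$ extends to the product by $(m,q,p)\mapsto(f(m),q,e^{h(m)}p)$. So we may assume that $R$ is the model chart, and multiply it by a large box.
\end{proof}

A Legendrian link is \emph{loose} if each component has a loose chart disjoint from the other components. A Weinstein manifold of dimension at least six is \emph{flexible} if it is Weinstein homotopic to one with loose attaching link. This includes the subcritical case, where the link is empty.

\begin{thm}[{\cite[Chapter 14]{CE}}]\label{CEthm}
Two flexible Weinstein structures on a domain of dimension at least six are Weinstein homotopic, provided that their symplectic forms are homotopic as non-degenerate two-forms.
\end{thm}

\section{Positive loops and displacement of cocores.}\label{positive}

Our convention is $\iota_{X_H}d\lambda=-dH$. A Hamiltonian $H$ is \emph{conical} if $dH(Z)=H$ outside a compact set, which is independent of time if $H$ is time-dependent. Its flow is complete, and is described at infinity by a contact isotopy of the boundary.

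\begin{dfn}\label{posdisp}
A properly embedded cocore $C$ is \emph{positively displaceable} if there is a conical Hamiltonian $H_t$, non-negative outside a compact set, whose time one map takes $C$ to a Lagrangian disjoint from $C$.
\end{dfn}

The sign condition is essential. A cotangent fiber can be moved to another fiber, but only by Hamiltonians which take both signs at infinity.

A path of Legendrians is \emph{positive} if the contact form is positive on its velocity. A loop of Legendrians is \emph{contractible} if it is so in the space of Legendrian submanifolds.

\begin{lem}\label{loop}
Let $n\geq2$. If the belt sphere $\Lambda$ of a properly embedded cocore $C$ lies in a contractible positive loop, then $C$ is positively displaceable.
\end{lem}

\begin{proof}
Let $\Lambda_{t,u}$ be a family of loops based at $\Lambda$, constant for $u=0$ and positive for $u=1$. A contact Hamiltonian generates a given Legendrian isotopy as soon as it has the right values along the Legendrians. So these loops are generated by contact Hamiltonians $h_{t,u}$ with $h_{t,0}=0$ and with $h_{t,1}>0$ everywhere. Extend them to conical Hamiltonians on $X$, equal to zero for $u=0$, and let $F_{t,u}$ be the flows.

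The Lagrangians $F_{1,u}(C)$ agree with $C$ outside a compact set. Since $H^1_c(\R^n)=0$, there is a compactly supported Hamiltonian isotopy $G_u$ with $G_u(C)=F_{1,u}(C)$.

Identify $C$ with $\R^n$ so that $Z$ is the radial field outside a ball. A non-zero linear function on $\R^n$ has no critical points and extends to a conical Hamiltonian on $X$. Its flow $e_t$ satisfies $e_\epsilon(C)\cap C=\emptyset$ for all small $\epsilon>0$.

Now consider the isotopy $e_{\epsilon t}\circ G_t^{-1}\circ F_{t,1}$. At time one it takes $C$ to $e_\epsilon(C)$. For small $\epsilon$ its Hamiltonian is positive at infinity, because $h_{t,1}>0$ and $G_t$ is compactly supported.
\end{proof}

The lemma applies to every cocore when the boundary is non-orderable. By Eliashberg--Kim--Polterovich \cite{EKP}, this is the case for the boundary of $F\times\C^2$ for any Weinstein manifold $F$, and in particular for $S^{2n-1}$ with $n\geq2$. Further examples are given in \cite{HS}. For the sphere there is also a direct argument, using loops of the kind found in \cite{CFP}.

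\begin{ex}\label{sphere}
A closed Legendrian $\Lambda\subset S^{2n-1}$, $n\geq2$, lies in the complement of a point. This complement is $\C^{n-1}\times\R$ with the contact form $dz+\frac12\omega(v,dv)$. The maps
\[
\theta_w(v,z)=\big(v+w,\ z-\tfrac12\omega(w,v)\big)
\]
preserve the form. Put $w(t)=(re^{it},0,\dots,0)$. The form evaluates on the velocity of $\theta_{w(t)}(v,z)$ to $\omega(v,w')+r^2/2$, which is positive for all $(v,z)\in\Lambda$ when $r$ is large. So the loop $\theta_{w(t)}(\Lambda)$ is positive, and it is contracted by shrinking $r$. Its base point is Legendrian isotopic to $\Lambda$. Conjugating by an ambient contact isotopy gives a contractible positive loop through $\Lambda$.
\end{ex}

\section{The construction.}\label{construction}

In this section and the next, $X$ is a generic Weinstein manifold and $p$ is a zero of index $n$. We fix a subset $A\subset X$ in one of two ways.
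\begin{itemize}
\item \emph{Cocore case:} $A=C_p$, and $A$ is positively displaceable.
\item \emph{Skeleton case:} $A=\sk$, and $A$ is displaceable as in Theorem \ref{general}(b).
\end{itemize}
We work in the contact manifold
\[
M=X\times J^1\R,\qquad \beta=\lambda+dz-\sigma\,ds,
\]
where $(s,\sigma,z)$ are the coordinates on $J^1\R$, whose origin we denote by $0$. We consider the closed subsets
\[
\Sigma=\sk\times\{\sigma=z=0\},\qquad P_0=A\times j^1(s^2).
\]
They meet along $(A\cap\sk)\times\{0\}$. In the cocore case this is a single point. We will move $P_0$, without creating new intersections with $\Sigma$, until this intersection degenerates.

\subsection{Traces of isotopies.}

Let $\alpha=dz+\lambda$ on $X\times\R$. A Hamiltonian $H$ on $X$ lifts to the vector field $X_H+(H-\lambda(X_H))\partial_z$. This field preserves $\alpha$, and $\alpha$ evaluates on it to $H$. Its flow commutes with the translations $T_c$ in the $z$-direction. We identify $A$ with $A\times\{0\}\subset X\times\R$, and write $L+c$ for $T_c(L)$.

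Let $\Phi_s$, $s\in\R$, be a family of compositions of such flows, and define $h_s$ by $\alpha(\partial_s\Phi_s)=h_s\circ\Phi_s$. Its \emph{suspension}
\[
\widehat\Phi(m,s,\sigma)=\big(\Phi_s(m),\ s,\ \sigma+h_s(\Phi_s(m))\big),\qquad m\in X\times\R,
\]
is a diffeomorphism of $M$ preserving $\beta$. The set $\widehat\Phi(P_0)$ is the \emph{trace} of the path
\[
L_s=\Phi_s(A+s^2).
\]
Its $\sigma$-coordinate is the \emph{speed} of the path, meaning the value of $\alpha$ on the velocity. Hence $\widehat\Phi(P_0)$ meets $\Sigma$ exactly where a point of $L_s$ lies on $\sk\times\{0\}$ and has speed zero.

\subsection{Moving $P_0$.}

\begin{prop}\label{move}
Let $\cV$ be a neighborhood of $\sk\times\{0\}$ in $M$. There is a contact isotopy $\Psi_t$ of $M$, $t\in[0,1]$, starting at the identity, such that the sets $P_t=\Psi_t(P_0)$ have the following properties.
\begin{enumerate}
\item $\Psi_t$ is the identity near $P_0$ outside a compact subset of $P_0$, and the images of that subset stay in $\cV$.
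\item $P_t\cap\Sigma=(A\cap\sk)\times\{0\}$ for all $t$.
\item In a neighborhood of this intersection which is independent of $t$, we have $P_t=A\times j^1\phi_t$, and $\Psi_t$ acts by adding $j^1(\phi_t-s^2)$ in the factor $J^1\R$. Here $\phi_t(s)$ is a smooth family of functions with $\phi_0=s^2$.
\item For $t<1$, the function $\phi_t$ has a non-degenerate local minimum $\phi_t(0)=0$. For $t$ close to $1$, we have $\phi_t=(1-t)s^2-cs^3$ on a fixed neighborhood of $s=0$, with a constant $c>0$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{The data.} Invert the displacing isotopy. This gives a Hamiltonian $H_u$, $u\in[0,1]$, which satisfies $H_u\leq E$ for some constant $E\geq0$, and whose time one map takes $A$ to a set $A'$ disjoint from $A$. Let $g_u$ be its lifted flow on $X\times\R$. Since $\sk$ is compact, there is a constant $B$ such that every $g_u(A)$ meets $\sk\times\R$ only at heights $|z|<B$.

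Choose $K\colon X\to[0,1]$ equal to $1$ near $A$ and to $0$ near $A'$. In the skeleton case we take $K$ compactly supported. In the cocore case $A$ and $A'$ are cones at infinity, and we take $K$ to be $Z$-invariant outside a compact set. In both cases the flow of $K$ is complete. Let $k_b$ be the lifted time $b$ flow of $-K$. Then
\begin{equation}\label{kb}
k_b=T_{-b}\ \text{ near }A\times\R,\qquad k_b=\mathrm{id}\ \text{ near }A'\times\R .
\end{equation}

Fix cut-off functions $\tau,\nu\colon\R\to[0,1]$ as follows. The function $\tau$ vanishes outside $[2,6]$, equals $1$ on $[3,5]$, and is monotone on $[2,3]$ and on $[5,6]$. The function $\nu$ is supported in $(-2,4)$ and equals $1$ on $[-1,3]$.

Finally, fix a function $\psi_*\colon\R\to\R$ such that:
\begin{itemize}
\item $\psi_*=s^2$ for $s\leq1$ and for $s\gg0$, and $\psi_*>0$ for $s\neq0$;
\item its critical points are $0$, one maximum in $(1,2)$, and a minimum at $s=4$ with $\psi_*(4)>B$;
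\item $\psi_*'<-E\tau'$ on $[2,3]$, and $\psi_*'>E|\tau'|$ on $[5,6]$.
\end{itemize}

\emph{The family.} For a function $\psi$ and numbers $a\in[0,1]$, $b\geq0$, put
\[
\Phi_s=T_{\psi(s)-s^2}\circ k_{b\nu(s)}\circ g_{a\tau(s)},
\qquad\text{so that}\qquad
L_s=k_{b\nu(s)}\,g_{a\tau(s)}(A)+\psi(s).
\]
Suppose that $\psi=\psi_*$ on $[2,\infty)$, and that either $b=0$ or $a=1$. We examine the trace of $L_s$ interval by interval.
\begin{itemize}
\item For $s\leq2$, \eqref{kb} gives $L_s=A+\phi(s)$, where $\phi=\psi-b\nu$. The trace meets $\Sigma$ only where $\phi=\phi'=0$.
\item For $2\leq s\leq3$, the map $k_{b\nu(s)}=k_b$ is independent of $s$ and preserves $\alpha$. So the speed is at most $\psi_*'+E\tau'$, which is negative.
\item For $3\leq s\leq5$, we have $L_s=g_a(A)+\psi_*(s)$, by \eqref{kb} if $b\neq0$. The speed vanishes only at $s=4$, and $L_4$ misses $\sk\times\{0\}$ because $\psi_*(4)>B$.
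\item For $5\leq s\leq6$, the speed is at least $\psi_*'-E|\tau'|$, which is positive.
\item For $s\geq6$, we have $L_s=A+\psi_*(s)$, which misses $\sk\times\{0\}$.
\end{itemize}
Thus all intersections with $\Sigma$ come from critical points of $\phi$ in $(-\infty,2]$ with value zero. The second item is the key one: the speed stays negative however large $b$ is.

\emph{The isotopy.} We vary $(\psi,a,b)$ in three stages, joined smoothly.

In the first stage $a=b=0$, and $\psi$ moves linearly from $s^2$ to $\psi_*$. Here $L_s=A+\psi(s)$, and $\psi>0$ for $s\neq0$, so no new intersections occur.

In the second stage $\psi=\psi_*$ and $b=0$, while $a$ increases from $0$ to $1$.

In the third stage $a=1$, and $b$ increases from $0$ to $\psi_*(2)+1$. We keep $\psi=\psi_*$ on $[2,\infty)$. On $(-\infty,2]$ we set $\psi=\phi+b\nu$, where $\phi$ equals $s^2$ for $s\leq-2$ and equals $\psi_*-b$ near $s=2$. We let $\phi$ move through functions with exactly two critical points: a non-degenerate minimum $\phi(0)=0$, and a maximum in $(0,2)$. The value $\phi(2)$ ends at $-1$. So we can lower the maximum until it merges with the minimum at the final moment, with $\phi=(1-t)s^2-s^3$ for $|s|\leq\frac12$ and $t$ close to $1$.

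We obtain a family $\Phi_{t,s}$ which is the identity for $t=0$, and also for $s$ outside a compact interval. Its suspensions satisfy (2), (3) and (4).

\emph{Compact support.} Let $F_{t,s}\colon X\to\R$ be the Hamiltonian generating $t\mapsto\Phi_{t,s}$. The union over all $t,t',s$ of the sets $\Phi_{t',s}\Phi_{t,s}^{-1}(\sk\times\R)$ projects to a compact subset of $X$. Multiply $F_{t,s}$ by a compactly supported function on $X$ which equals $1$ near that subset.

The new flow agrees with $\Phi_{t,s}$ near $\Phi_{t,s}^{-1}(\sk\times\R)$, since the relevant trajectories stay where the Hamiltonian is unchanged. Both are diffeomorphisms, so their inverses agree near $\sk\times\R$. Hence the sets $P_t$ are unchanged near $\sk\times J^1\R$, and (2), (3), (4) persist. Only a compact part of $P_0$ now moves.

\emph{Small support.} The contact flow
\begin{equation}\label{scaling}
(x,s,\sigma,z)\longmapsto\big(Z^w(x),\ e^{w/2}s,\ e^{w/2}\sigma,\ e^wz\big)
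\end{equation}
preserves $\Sigma$ and $P_0$. For $w\ll0$ it carries any given compact set into $\cV$. Conjugating by it gives (1). This replaces $\phi_t(s)$ by $e^w\phi_t(e^{-w/2}s)$, so (4) holds with $c=e^{-w/2}$.
\end{proof}

\section{Finding a loose chart.}\label{finding}

\begin{prop}\label{looseprop}
In both cases, $\Sigma\subset M$ has a loose chart whose intersection with $\Sigma$ is contained in $S_p\times\{\sigma=z=0\}$.
\end{prop}

The plan is to isotope $\Sigma$ so that it contains a piece of $P_0$, and then to let that piece move as in Proposition \ref{move}.

\subsection{Local coordinates and surgery.}

Choose Darboux coordinates $(x,\xi)$ centered at $p$, with $S_p=\{\xi=0\}$ and $C_p=\{\xi=2x\}$. Write $\lambda=-\xi\,dx+df$ with $f(p)=0$. As $\lambda$ vanishes on both Lagrangians, $f=0$ on $S_p$ and $f=|x|^2$ on $C_p$. Replace $z$ by $z+f$. This identifies a neighborhood $\cU$ of the point $o=(p,0)\in M$ with a neighborhood of the origin in $J^1\R^N$, where $N=n+1$ and the base coordinates are $y=(x,s)$. In these coordinates
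\begin{equation}\label{local}
\Sigma=j^1(0),\qquad C_p\times j^1\phi=j^1\big(|x|^2+\phi(s)\big),\qquad S_p\times j^1\phi=j^1\big(\phi(s)\big).
\end{equation}

Fix a smooth positive function $\eta$ on $(1,\infty)$, with $\eta(r)=(r-1)^{3/2}$ near $1$ and $\eta(r)=r$ for $r\geq2$. Let $d(y)$ be a function with a non-degenerate local minimum $d(0)=0$. Let $\epsilon>0$ be such that the component $D$ of $\{d\leq2\epsilon\}$ containing $0$ is a compact ball with no other critical points.

The Legendrians $j^1(0)$ and $j^1d$ touch at the origin. Their \emph{$\epsilon$-surgery} is obtained by removing both sheets over $D$ and inserting the two sheets
\[
z=\tfrac12\big(d\pm\epsilon\,\eta(d/\epsilon)\big)\qquad\text{over }D\cap\{d\geq\epsilon\}.
\]
These sheets meet in a cusp edge over $\{d=\epsilon\}$, are otherwise disjoint, and join the old sheets smoothly over $\partial D$. The result is a smooth Legendrian which depends smoothly on $d$ and $\epsilon$. The new part is close to the origin of $J^1\R^N$ when $d$ is $C^1$-small on $D$ and $D$ is small. We denote the surgery by $\#_\epsilon$.

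\subsection{Proof of Proposition \ref{looseprop} in the cocore case.}

\emph{Step 1: a trivial surgery.} Let $\rho=|y|$. Choose a Legendrian sphere $O\subset J^1\R^N$ whose front is rotationally symmetric and consists of two disjoint sheets over a ball, joined along a cusp edge over its boundary. We require that:
\begin{itemize}
\item the upper sheet is $z=\rho^2$ near $\rho=0$;
\item the lower sheet is negative at $\rho=0$;
\item both sheets have positive derivative in $\rho$ for $\rho>0$.
\end{itemize}
Then $O$ meets the zero section only at the origin, and its lower sheet crosses $z=0$ at exactly one value of $\rho$.

For small $\epsilon$, the front of $j^1(0)\,\#_\epsilon\,O$ is obtained by rotating the following curve. It comes in from infinity along $z=0$ and turns at the cusp created by the surgery. It then runs outward along the upper sheet of $O$, and turns again at the cusp of $O$. Finally it returns along the lower sheet to $\rho=0$, crossing its first arc once. This is the curve obtained from $z=0$ by one Legendrian Reidemeister I move. Undoing the move and rotating gives a compactly supported Legendrian isotopy from $j^1(0)\,\#_\epsilon\,O$ to the zero section.

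Rescale $y$ and the momenta by a small factor, and $z$ by its square. This preserves $z=\rho^2$, and places both $O$ and the isotopy inside $\cU$. Further decreasing $\epsilon$ is also an isotopy inside $\cU$. So $\Sigma\,\#_\epsilon\,O$ is isotopic to $\Sigma$ for all small $\epsilon$.

\emph{Step 2: moving the sphere.} By \eqref{local}, the closed sets $O$ and $P_0$ agree near $o$. Each meets $\sk\times\{0\}$ only at $o$. Hence $O\cap\cV=P_0\cap\cV$ for some neighborhood $\cV$ of $\sk\times\{0\}$. Apply Proposition \ref{move} with this $\cV$, and put
\[
O_t=(O\setminus\cV)\cup(P_t\cap\cV).
\]
This is an isotopy of embedded Legendrian spheres, each meeting $\Sigma$ only at $o$. There is a neighborhood $\cU'\subset\cU$ of $o$, independent of $t$, in which
\[
O_t=j^1d_t,\qquad d_t=|x|^2+\phi_t(s).
\]

Fix $t_1<1$. For sufficiently small $\epsilon$, the surgeries $\Sigma\,\#_\epsilon\,O_t$ are defined and embedded for all $t\in[0,t_1]$, and they form an isotopy. Together with Step 1, we get an isotopy from $\Sigma$ to $\Sigma\,\#_\epsilon\,O_{t_1}$. It is a Legendrian isotopy of a disc in $S_p\times\{\sigma=z=0\}$, fixed near the boundary of the disc and disjoint from the rest of $\Sigma$. By the isotopy extension theorem, it is induced by an ambient contact isotopy which fixes the rest of $\Sigma$.

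\emph{Step 3: the chart.} Take $\mu=1-t_1$ small, so that $d_{t_1}=|x|^2+\mu s^2-cs^3$ near the origin. Put $m=\mu^3/c^2$ and substitute
\[
s=(\mu/c)\,s',\qquad x=m^{1/2}x',\qquad z=m\,z' .
\]
The function $d_{t_1}$ becomes $d'=|x'|^2+s'^2-s'^3$, which is independent of $\mu$. The momenta are rescaled by $m^{1/2}$ and by $mc/\mu$. All these factors tend to zero with $\mu$. So any fixed compact set in the primed coordinates lies in $\cU'$ when $\mu$ is small.

The only non-zero critical value of $d'$ is $4/27$. We may therefore increase $\epsilon$ to $m/100$, by a further Legendrian isotopy inside $\cU'$. It remains to find a loose chart in the fixed model
\[
j^1(0)\,\#_{1/100}\,j^1d'\subset J^1\R^N .
\]

Consider the segment of the positive $s'$-axis which runs from the cusp edge to just beyond $s'=1$. Over a thin neighborhood of this segment, the front consists of two sheets with average $d'/2$. Their difference vanishes to order $3/2$ along the cusp edge. It is then positive until it changes sign transversally along the hypersurface $\{d'=0\}$ through $x'=0$, $s'=1$.

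Choose coordinates on this neighborhood, one of which is a function $u$ such that the cusp edge is $\{u=0\}$ and the hypersurface is $\{u=1\}$. The difference of the sheets is then $u^{3/2}(1-u)$ times a smooth positive function. Lemma \ref{loosefacts}(1) provides a loose chart in the model, and for small $\mu$ this chart lies in $\cU'$. Pulling it back by the ambient isotopy gives the required chart for $\Sigma$. \qed

\subsection{Proof of Proposition \ref{looseprop} in the skeleton case.}

We carry out the same steps in the factor $J^1\R$, and multiply by $\sk$. Since $\sk$ is singular, we must check that the isotopies are ambient.

Suppose that a contact isotopy $\theta_t$ of $J^1\R$ has conformal factors $e^{f_t}$. As $\lambda(Z)=0$, it lifts to the contact isotopy
\[
(x,m)\longmapsto\big(Z^{f_t(m)}(x),\ \theta_t(m)\big)
\]
of $M$. The lift has the same contact Hamiltonian, pulled back to $M$. It takes $\sk\times\ell$ to $\sk\times\theta_t(\ell)$ for any curve $\ell$, and does the same with $S_p$ in place of $\sk$.

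Let $O'\subset J^1\R$ be the sphere of Step 1 for $N=1$, and put $O=\sk\times O'$. By Step 1 and the lifting just described, $\Sigma$ is ambient isotopic to $\sk\times(j^1(0)\,\#_\epsilon\,O')$.

The sets $O$ and $P_0$ agree near $\sk\times\{0\}$, so we can define $O_t$ as in Step 2. It meets $\Sigma$ exactly along $\sk\times\{0\}$, and near there it equals $\sk\times j^1\phi_t$. For $t\in[0,t_1]$, define $\Sigma_t$ from $\Sigma\cup O_t$ by performing the $\epsilon$-surgery of $j^1(0)$ and $j^1\phi_t$ in the factor $J^1\R$.

The family $\Sigma_t$ is covered by three parts:
\begin{itemize}
\item a part which does not move;
\item a part which is moved by $\Psi_t$;
\item a part $\sk\times\ell_t$, where $\ell_t$ is the surgered curve near the origin.
\end{itemize}
By Proposition \ref{move}(3), the contact Hamiltonian of $\Psi_t$ near the overlap of the last two parts is $\partial_t\phi_t(s)$. Generate $\ell_t$ by a contact Hamiltonian on $J^1\R$ which equals $\partial_t\phi_t$ near the ends of $\ell_t$ lying on $j^1\phi_t$, and which vanishes near the ends lying on the zero section. These Hamiltonians fit together on a neighborhood of $\Sigma_t$. Cutting off outside that neighborhood gives an ambient contact isotopy which carries $\Sigma_0$ to $\Sigma_t$, and carries along the portion lying over $S_p$.

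Near $o$, by \eqref{local}, the front of $\Sigma_{t_1}$ is independent of $x$. Step 3 now applies with the term $|x|^2$ omitted, the enlargement of $\epsilon$ being performed in $J^1\R$. \qed

\section{Identifying $X\times Y$.}\label{identifying}

\begin{lem}\label{product}
Let $X^{2n}$ be a generic Weinstein manifold such that the conclusion of Proposition \ref{looseprop} holds at every zero of index $n$. Then $X\times Y$ is flexible for every Weinstein manifold $Y^{2d}$ with $d\geq2$.
\end{lem}

\begin{proof}
After a homotopy, $Y$ is generic. The Liouville field of $W=X\times Y$ is $Z_X+Z_Y$. Its zeros of index $n+d$ are the pairs $(p,q)$ of zeros of indices $n$ and $d$. The cocore $C_p\times C_q$ meets the skeleton $\sk_X\times\sk_Y$ only at $(p,q)$, so $W$ is generic.

The contact manifold $\partial W^{\rm sub}$ is the space of trajectories which start at a subcritical zero and do not converge to a subcritical zero. The attaching sphere of $(p,q)$ consists of the trajectories which converge to $(p,q)$.

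The hypersurface $X\times\partial Y^{\rm sub}$ is transverse to the Liouville field and meets each trajectory at most once. All trajectories through it start at subcritical zeros. Let $\Lambda_q\subset\partial Y^{\rm sub}$ be the attaching sphere of $q$. The trajectory through a point of the hypersurface converges to a zero if and only if the point lies in $\sk_X\times\bigcup_q\Lambda_q$. It converges to $(p,q)$ if and only if the point lies in $S_p\times\Lambda_q$.

It therefore suffices to find, for each $(p,q)$, a loose chart for $\sk_X\times\bigcup_q\Lambda_q$ in $X\times\partial Y^{\rm sub}$ which meets this set only in $S_p\times\Lambda_q$. Such a chart embeds in $\partial W^{\rm sub}$. There it is a loose chart for the attaching sphere of $(p,q)$, disjoint from the other attaching spheres.

A small neighborhood of a point of $\Lambda_q$ is strictly contactomorphic to a neighborhood $U$ of the origin in $J^1\R^{d-1}$, with $\Lambda_q$ corresponding to the zero section. As $d-1\geq1$, Proposition \ref{looseprop} and Lemma \ref{loosefacts}(2) give a loose chart for $\sk_X\times\R^{d-1}$ in $X\times J^1\R^{d-1}$, which meets this set only in $S_p\times\R^{d-1}$. The flow \eqref{scaling}, with $s,\sigma\in\R^{d-1}$, preserves both sets. For $w\ll0$ it moves the chart into $X\times U$.
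\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Under (c), $X$ is generic. Under (a) or (b), we first make it generic by a homotopy. This preserves (a), by Gray's theorem. It also preserves (b): conjugating by the Liouville flow shows that the skeleton is displaceable if and only if every compact set is, and the latter property is invariant under symplectomorphisms.

For generic $X$, Lemma \ref{loop} shows that (a) implies (c). Under (c) we are in the cocore case at every zero of index $n$, and under (b) we are in the skeleton case. Now apply Proposition \ref{looseprop} and Lemma \ref{product}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Make $X$ generic. By Example \ref{sphere} and Lemma \ref{loop}, all its cocores are positively displaceable. Hence $X\times Y$ is flexible, by Theorem \ref{general}. The manifold $\C^n\times Y$ is subcritical, so it is flexible too.

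The filling is diffeomorphic to a ball, by \cite{Gr} for $n=2$ and by \cite[Theorem 1.5]{Mc} for $n\geq3$. Choose an orientation preserving diffeomorphism. Any two non-degenerate two-forms on a ball which induce the same orientation are homotopic through non-degenerate forms. Thus $X\times Y$ and $\C^n\times Y$ are completions of flexible structures on the same domain, with homotopic two-forms. Theorem \ref{CEthm} gives the first statement.

Let $X'$ be the completion of a Weinstein filling of $S^{2n'-1}$, $n'\geq2$. Applying the first statement twice, we find that $X\times X'$ is deformation equivalent to $\C^n\times X'$, and that this is deformation equivalent to $\C^n\times\C^{n'}$.
\end{proof}

\section{Extensions and further research.}

Theorem \ref{main} does not settle the problem of symplectic structures which are standard at infinity. It says nothing when $Y$ is a point, or a surface such as $T^*S^1$. Our construction needs two extra variables: $z$, to pass over the skeleton at non-zero height, and $s$, to record the displacing isotopy. The theorem also does not cover Liouville fillings which are not Weinstein, because looseness is used one handle at a time.

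It does restrict what an exotic Stein filling of the standard sphere could look like. Its completion would be a symplectic square root of $\C^{2n}$. No invariant whose non-triviality survives multiplication by $T^*S^2$, or passage to the square, could detect it.

Theorem \ref{general} applies to other filling problems as well. For example, by \cite{EKP} it applies to every Weinstein filling $X$ of the boundary of $F\times\C^2$, where $F$ is Weinstein. By Theorem \ref{CEthm}, the deformation class of $X\times Y$ is then determined by the underlying almost symplectic domain.

Finally, the hypotheses of Theorem \ref{general} cannot be replaced by the vanishing of ordinary symplectic cohomology. Murphy and Siegel \cite{MuS} construct empty manifolds whose symplectic cohomology with twisted coefficients is non-zero. By the K\"unneth formula, their products with $T^*S^2$ are not flexible. It would be interesting to know which empty total spaces of Lefschetz fibrations, for instance those of \cite{MaS}, have positively displaceable thimbles.

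\end{document}
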